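\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,palatino,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
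\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}

\title{Le th\'eor\`eme d'isog\'enie sur une extension galoisienne quelconque.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\abstractname}{Abstract.}
\begin{abstract}
We extend Faltings' isogeny theorem from a number field to all of its Galois extensions, finite or not.

Namely, let $A$ be any abelian variety over a number field. We show that each ideal of its $\ell$-adic monodromy algebra has the same commutant on the Tate module as the ideal it generates in the Mumford--Tate algebra. In particular a tensor decomposition respected by Galois is respected by the Mumford--Tate group.

It follows that the Mumford--Tate conjecture can fail only through an exterior power or a spin representation.
\end{abstract}

\tableofcontents

\section{Introduction.}

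Faltings \cite{faltings} determined the associative algebra generated by the Galois group of a number field acting on the Tate module of an abelian variety. For abelian varieties of $\mathrm{GL}_2$-type this algebra essentially determines the Galois image, and Alp\"oge \cite{alpoge} obtains both an isogeny estimate and an open image theorem by controlling it effectively. In higher rank the algebra no longer determines the image. The open image theorem then becomes the Mumford--Tate conjecture, which is open even with no demand for effectivity.

The basic difficulty is that the algebra cannot see tensor products. A representation $V_1\otimes V_2$ of a product of two groups can be just as irreducible as the standard representation of $\GSp_{2g}$. Such representations do occur, as Mumford showed \cite{mumford-note}, and the problem is to prove that they occur only when Hodge theory says they should.

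A tensor decomposition does produce endomorphisms of the Tate module over an \emph{infinite} Galois extension, namely the one cut out by $V_2$. In this paper we show that all endomorphisms which appear over Galois extensions are accounted for by the Mumford--Tate group. This is Theorem \ref{isogeny}, and it holds for every abelian variety. Its core is Theorem \ref{simple}. The consequences for the size of the Galois image are Corollaries \ref{mt} and \ref{numerical}.

\subsection{Main theorems.}

Fix a prime $\ell$ and embeddings $\Qbar\subseteq\CC$ and $\Qbar\subseteq\Qbar_\ell$. For an abelian variety $A$ over a number field $K\subseteq\Qbar$, write $V:=H_1(A(\CC),\Q)$ and $V_\ell:=V\otimes\Q_\ell$. Write $\rho$ for the Galois representation on $V_\ell$, $H$ for the identity component of the Zariski closure of its image, and $M$ for the Mumford--Tate group. One knows that $H\subseteq M_{\Q_\ell}$, and the Mumford--Tate conjecture asserts equality. Write $\h\subseteq\g$ for the Lie algebras over $\Qbar_\ell$ of the derived groups of $H$ and $M$.

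\begin{thm}\label{isogeny}
Let $A/K$ be an abelian variety over a number field. Let $L/K$ be a Galois extension, possibly infinite. Let $\af$ be the Lie algebra of $\rho(\Gal(\Qbar/L))$, and let $\bfr$ be the ideal of $\Lie M_{\Q_\ell}$ generated by $\af$. Then:
$$\End_{\af}(V_\ell)=\End_{\bfr}(V_\ell).$$
In particular, if $A[\ell^2]\subseteq A(L)$, then $\End_{\Gal(\Qbar/L)}(V_\ell)$ is stable under conjugation by $M$.
\end{thm}\noindent
The case $L=K$ is Faltings' theorem, which we use. As usual one treats homomorphisms by passing to a product. For an example, suppose that $M=\GSp_{2g}$, with $g$ arbitrary. Then for every Galois $L/K$, either $\Gal(\Qbar/L)$ acts absolutely irreducibly on $V_\ell$, or all of $A[\ell^\infty]$ is defined over a finite extension of $L(\mu_{\ell^\infty})$.

\begin{thm}\label{simple}
Let $A/K$ be an abelian variety over a number field. Then: the image of $\h$ in each simple factor of $\g$ is a simple Lie algebra.
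\end{thm}

To state the corollaries we need a definition. Each irreducible constituent of the $\g$-module $V\otimes\Qbar_\ell$ is a tensor product of irreducible modules for the simple factors of $\g$.

\begin{defn}
The nontrivial modules occurring in these tensor products are the \emph{blocks} of $A$. A block is \emph{exceptional} if $\h$ acts on it as $\mathfrak{sl}_n$ acts on $\bigwedge^k$, with $n\geq5$ and $2\leq k\leq n-2$, or as $\mathfrak{so}_n$ acts on a spin or half-spin module, with $n\geq7$.\footnote{By triality this includes all three $8$-dimensional irreducible modules of $\mathfrak{so}_8$.}
\end{defn}

\begin{cor}\label{mt}
Let $A/K$ be an abelian variety over a number field with no exceptional block. Then: $H=M_{\Q_\ell}$.
\end{cor}

\begin{cor}\label{numerical}
Let $A/K$ be a $g$-dimensional abelian variety over a number field. Then: $H=M_{\Q_\ell}$ in each of the following cases.
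\begin{itemize}
\item All geometrically simple factors of $A$ have dimension at most $7$.
\item $\End_{\Qbar}(A)=\Z$, and $2g$ is neither of the form $2^m$ with $m\geq5$ nor a power of $\binom{2k}{k}$ with $k\geq3$ odd.
\end{itemize}
\end{cor}\noindent
If moreover $M=\GSp_{2g}$, then the adelic Galois image is open in $\GSp_{2g}(\mathbb{A}_{\Q}^{\mathrm{fin.}})$, by Cadoret--Moonen \cite{cadoret-moonen}.

\subsection{Technique.}

We sketch the proof of Theorem \ref{simple} when $M=\GSp_{2g}$. Suppose that $\h=\h_1\oplus\h_2$, and let $N\subseteq\mathrm{Sp}(V_\ell)$ be the group corresponding to $\h_2$. Moving the Tate module by $\nu\in N$ gives a point $x_\nu$ of the moduli space $\cA_g$. These points form a Galois-stable set, because Galois normalizes $N$. Those with $\|\nu\|\leq\ell^R$ have height $O(R)$.

Now reduce modulo a place $v$ with generic Frobenius. A suitable polynomial $f$ in Frobenius lies in $\h_1$. It commutes with $N$, so it is an endomorphism of the reduction of \emph{every} $x_\nu$, and its size does not depend on $\nu$. The coefficients of the polynomial lie in a totally real field $E$, so we will really work with $A\otimes\OO_E$.

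By itself this gives only a bounded $v$-adic saving. To amplify it we pass to the cover of $\cA_g$ which records the position of $\h_2$ modulo $\ell^k$. All the $x_\nu$ lift to this cover. Modulo $v$ the lifts lie on sheets where the recorded subalgebra commutes with $f$, and these make up a proportion $\ell^{-ck}$ of all sheets. Vanishing to very high order along them is therefore cheap. The pigeonhole principle and the product formula then give a hypersurface of degree $\ell^{O(k)}$ through all $x_\nu$ with $\log\|\nu\|\leq\ell^{c'k}$.

On the other hand, a zero estimate shows that a hypersurface through all $x_\nu$ with $\|\nu\|\leq\ell^R$ has degree exponential in $R$. This is where we use that $\g$ is simple. The two bounds are incompatible for large $k$.

\subsection{Remarks.}

The closest results on the Mumford--Tate conjecture are those of Pink \cite{pink} and Vasiu \cite{vasiu}, which build on work of Serre, Chi, and Tankeev. They exclude tensor products by numerical or local hypotheses. For instance Theorem 5.14 of \cite{pink} treats the case $\End_{\Qbar}(A)=\Z$ provided that $2g$ is neither $a^k$ nor $\binom{2k}{k}$ with $k\geq3$ odd. Theorem 1.3.4 of \cite{vasiu} treats type $C_n$ for $n$ odd, and leaves open $\GSp_8$, the case studied by Noot \cite{noot}. Lemma \ref{blocks} below is in the spirit of Vasiu's shifting process and of Commelin's theorem on products \cite{commelin}.

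The idea of transporting structure from a single reduction to the number field, by confining a Galois-stable set of points to a $v$-adic tube, is due to Xie--Yang \cite{xie-yang}. They apply equidistribution to torsion points and so reprove Faltings' theorem. Our points have unbounded height, so equidistribution of small points is not available. Gaining by passage to a large \'etale cover goes back to Siegel's theorem on integral points. The zero estimate follows the pattern of Philippon's \cite{philippon}, with Hecke correspondences used as in Edixhoven--Yafaev \cite{edixhoven-yafaev}. For the use of stabilizers compare Ullmo \cite{ullmo}.

We do not prove the whole Mumford--Tate conjecture. When $\h$ is simple there is no second ideal to commute with $f$, and the method does not show that $\h$ fills out $\g$ on an exceptional block. Also, unlike the results of \cite{alpoge}, nothing here is height-free: the constants in the proof depend on $A$.

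\section{Results from the literature.}

\subsection{Monodromy groups.}

\begin{thm}\label{known}
Let $A/K$ be an abelian variety over a number field. Then:
\begin{enumerate}
\item \emph{(Deligne \cite{deligne-hodge}.)} Hodge classes on abelian varieties are absolute Hodge, and hence $H\subseteq M_{\Q_\ell}$.
\item \emph{(Faltings \cite{faltings}.)} $H$ is reductive, and $H$ and $M_{\Q_\ell}$ have the same commutant on $V_\ell$, namely $\End_{\Qbar}(A)\otimes\Q_\ell$.
\item \emph{(Pink \cite[Corollary 5.11]{pink}.)} Each simple ideal of $\h$ is classical and acts through minuscule representations.
\item \emph{(Vasiu \cite[Theorems 1.3.1 and 1.3.6]{vasiu}.)} $H$ and $M_{\Q_\ell}$ have the same connected centre. If $\g$ has no factor of type $D_4$, then no simple ideal of $\h$ surjects onto two distinct simple factors of $\g$.
\end{enumerate}
\end{thm}

By (2), every irreducible $\g$-constituent of $V\otimes\Qbar_\ell$ is irreducible under $\h$. Hence so is every block. In particular $\h$ has nonzero image in each simple factor of $\g$.

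\subsection{Geometry.}

We will use the following four facts.

\begin{itemize}
\item (Deligne, Andr\'e \cite{andre}.) The connected algebraic monodromy group of a polarized integral variation of Hodge structure on a smooth connected variety is normal in the generic Mumford--Tate group. It is trivial only if the period map is constant.
\item (Mumford \cite{mumford-prop}.) The degree of a subvariety of a Siegel modular variety of neat level, taken in the Satake compactification with respect to the Hodge bundle, is its volume for the corresponding invariant K\"ahler form.
\item (De Jong \cite[Theorem 6.5]{dejong}.) An integral flat projective scheme over a complete discrete valuation ring has a regular projective alteration in which the preimage of a given proper closed subset containing the special fibre is a strict normal crossings divisor.
\item (Waldschmidt, Skoda \cite{waldschmidt}.) If a nonzero polynomial of degree $\delta$ vanishes to order at least $D$ at each point of a finite subset of $\CC^n$, then some nonzero polynomial of degree at most $n\delta/D$ vanishes on that subset.
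\end{itemize}

\section{Setup.\label{setup}}

From here through Section \ref{proof of simple} we suppose that two distinct simple ideals $\h_1,\h_2$ of $\h$ both have nonzero image in a simple factor $\g_1$ of $\g$. We enlarge $K$ freely. In particular we assume that $\rho$ takes values in $H(\Q_\ell)$.

\subsection{A polynomial in Frobenius.}

Frobenius elements at good places are semisimple. By Chebotarev there is a good place $v\nmid\ell$ whose Frobenius $\pi$ has as many distinct eigenvalues as a generic element of $H$. The eigenspaces of $\pi$ are then the weight spaces of a maximal torus of $H_{\Qbar_\ell}$.

Let $y\in\h_1$ be a coroot for this torus. It acts on the eigenspace of an eigenvalue $\alpha$ by an integer $n_\alpha$. A polarization pairs the eigenspaces of $\alpha$ and $\overline{\alpha}$, so $n_{\overline\alpha}=-n_\alpha$. Let $\Phi$ be the polynomial of least degree with $\Phi(\alpha)=\sqrt{-1}\,n_\alpha$ for all $\alpha$. Its coefficients lie in a CM field and are fixed by complex conjugation, so they are totally real. By construction
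$$\Phi(\pi)=\sqrt{-1}\,y.$$

\subsection{A coefficient field.}

The $\Q$-simple factor of the simply connected cover of $M^{\mathrm{der}}$ which contains $\g_1$ has the form $\Res_{F/\Q}G_0$. Here $F\subseteq\Qbar$ is totally real, $G_0$ is absolutely simple and noncompact at some real place, and $\g_1=\g_0\otimes_F\Qbar_\ell$ with $\g_0:=\Lie G_0$.

\begin{lem}\label{field}
There is a totally real number field $E\supsetneq F$ containing the coefficients of $\Phi$ such that the following holds. Write $\lambda$ for the prime of $E$ given by $E\subseteq\Qbar_\ell$.
\begin{itemize}
\item $H$ splits over $E_\lambda$.
\item There is a prime $\lambda'\neq\lambda$ of $E$ which has the same restriction as $\lambda$ to every proper subfield of $E$.
\end{itemize}
\end{lem}

\begin{proof}
By Krasner's lemma there is a totally real $E_0\supseteq F$ which contains the coefficients and has the first property. Let $q\neq2,\ell$ split completely in $E_0$. Choose a totally positive $a\in E_0$ which is a square at the primes above $\ell$, a uniformizer at one prime above $q$, and a unit at the other primes above $q$. Let $E:=E_0(\sqrt a)$.

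An inertia group at $q$ acts on the embeddings $E\to\Qbar$ through a single transposition, which exchanges two embeddings agreeing on $E_0$. If $E'\subsetneq E$, then the fibres of restriction to $E'$ have at least two elements, so this transposition preserves each of them. Hence $E'\subseteq E_0$. We take $\lambda'$ to be the conjugate of $\lambda$ over $E_0$.
\end{proof}

Let $\psi$ be a polarization of $V$. The $\Q$-Hodge structure $V\otimes E$ is polarized by $\tr_{E/\Q}\psi$. It contains a self-dual $\OO_E$-lattice $\Lambda$: in a symplectic basis take copies of $\OO_E$ and of the inverse different. Let $B$ be the corresponding principally polarized abelian variety. It is isogenous to a power of $A$. We enlarge $K$, replacing $v$ by a place above it, so that $B$, this isogeny, and all points of $B[\ell^2]$ are defined over $K$. Write $T:=T_\ell B$.

Let $f$ be a positive integer multiple of $\Phi(\pi)$ which is an endomorphism of the reduction of $B$ at $v$. Let $G:=G_0\otimes_FE$. It is a factor of the simply connected cover of $M_E^{\mathrm{der}}$, so it acts on $V\otimes E$. Let $\n\subseteq\g_0\otimes_FE_\lambda$ be the $E_\lambda$-form of the projection of $\h_2$ to $\g_1$. Let $N\subseteq G(E_\lambda)$ be the group generated by the exponentials of the nilpotent elements of $\n$. The group $G(E_\lambda)$ acts on $T\otimes\Q_\ell$ through the summand $V\otimes E_\lambda$.

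Since $\h_2$ is an ideal commuting with $\h_1$, and $\h_1$ injects into $\g_1$, we have:
\begin{itemize}
\item Galois normalizes $\n$ and $N$;
\item $f$ commutes with $\n$ and $N$;
\item $f$ does not commute with $\g_0\otimes_FE_\lambda$, which is spanned by the $G(E_\lambda)$-conjugates of $\n$.
\end{itemize}

Write $N(R):=\{\nu\in N:\ell^R\nu T\subseteq T\}$ for integers $R\geq 0$. Then $N(R)N(R')\subseteq N(R+R')$. Since $T$ is self-dual, $N(R)$ is closed under inversion.

\subsection{A locally symmetric variety.}

Let $\cA/\OO_K[1/\ell]$ be the moduli scheme of principally polarized abelian varieties of dimension $\dim B$ with full level $\ell^2$ structure. Embed its Satake compactification in some $\PP^m$ by modular forms of a common weight \cite[Chapter V]{faltings-chai}.

Let $o$ be the point of Siegel space given by $B$, and let $X:=G(E\otimes\R)\cdot o$. Since $\Lie G$ is a sub-Hodge structure of $\End(V\otimes E)$, this is a Hermitian symmetric subdomain. Write $n\geq1$ for its dimension.

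Let $C(r)\subseteq G(E_\lambda)$ be the subgroup which preserves $T$ and acts trivially on $T/\ell^{2r+2}T$. Let $\Gamma^\lambda\subseteq G(E)$ be the subgroup which, at each prime $\mathfrak p\neq\lambda$ of $E$, preserves $\Lambda_{\mathfrak p}$ and acts trivially on $\Lambda_{\mathfrak p}/\ell^2\Lambda_{\mathfrak p}$. Put $C:=C(0)$, $\Gamma:=\Gamma^\lambda\cap C$, and
$$S(r):=\Gamma^\lambda\backslash\bigl(X\times G(E_\lambda)/C(r)\bigr).$$
By strong approximation $S(r)$ is connected and $S(0)=\Gamma\backslash X$. There is a finite morphism $S(0)\to\cA_{\CC}$, sending $[x,a]$ to the abelian variety with complex structure $x$ and Tate module $aT$. Let $Z$ be its image.

For $\nu\in N$ let $x_\nu\in Z$ be the image of $[o,\nu]$. It is a $\Qbar$-point, represented by an abelian variety $B_\nu$ which is $\ell$-power isogenous to $B$. For $\sigma\in\Gal(\Qbar/K)$ we have
\begin{equation}\label{galois}
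\sigma(x_\nu)=x_{\sigma\nu\sigma^{-1}}.
\end{equation}

Implied constants may depend on everything chosen in this section. The letter $c$ denotes a positive constant of the same kind, which may change from line to line.

\section{A zero estimate.}

\begin{prop}\label{zero estimate}
Let $Q$ be a complex form of degree $\delta\geq1$ on $\PP^m$ which does not vanish identically on $Z$. Suppose that $Q(x_\nu)=0$ for all $\nu\in N(R)$. Then: $R\ll\log(2\delta)$.
\end{prop}

Call $Y\subseteq X$ \emph{algebraic} if it is an irreducible component of the preimage of a closed subvariety of some $S(r)$. For such a $Y$ and any $a\in G(E_\lambda)$, the image $Y_a$ of $Y\times\{a\}$ in any $S(r)$ is a closed irreducible subvariety. Degrees are taken with respect to the pullback of $\OO(1)$. They are thus volumes for a fixed invariant metric on $X$.

\subsection{Stabilizers.}

\begin{lem}\label{stabilizer}
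Let $Y\subsetneq X$ be algebraic with $o\in Y$. Let $\Theta$ be its stabilizer in $\Gamma^\lambda$. Then: $\Theta$ is bounded in $G(E_\lambda)$.
\end{lem}

\begin{proof}
Consider the variation of Hodge structure on $X$ with fibre $\g_0\otimes_FE$. Its Mumford--Tate algebra at $o$ is $\g_0$. So its generic Mumford--Tate algebra along $Y$ is a $\Q$-subalgebra of $\g_0\otimes_FE$ containing $\g_0$. Over $\Q$, the algebra $\g_0$ is a simple module over itself with endomorphism ring $F$. Hence this subalgebra is $\g_0\otimes_FE'$ for an $F$-subspace $E'\subseteq E$ containing $1$. Closure under brackets makes $E'$ a field.

The group $\Theta$ normalizes $\g_0\otimes_FE'$. So, in an $F$-basis of $\g_0$, the matrices of its adjoint action have entries in $E'$. These entries are bounded at $\lambda'$. If $E'\neq E$, then they are bounded at $\lambda$ by Lemma \ref{field}, and the lemma follows.

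Suppose that $E'=E$. Then $\dim Y>0$, because $E\neq F$. The group $\Theta_0:=\Theta\cap\Gamma$ contains the monodromy group of the smooth locus of $Y_1\subseteq S(0)$. By the theorem of Deligne and Andr\'e it is therefore Zariski dense in the $\Q$-simple group $\Res_{E/\Q}G$. Consequently the Lie algebra of the closure of $\Theta$ in $\mathrm{Aut}(X)$ is an ideal.

If this ideal were nonzero, then $Y$ would be stable under a noncompact real factor $G(E_\tau)$. By strong approximation $\Gamma\cdot G(E_\tau)$ is dense in $G(E\otimes\R)$. The closed set $\Gamma Y$ would then be all of $X$, which is impossible as $\dim Y<n$.

So $\Theta$ acts properly discontinuously on $X$, and $\Theta\backslash Y$ has positive volume. Since $\Theta_0\backslash Y$ has finite volume, $[\Theta:\Theta_0]$ is finite. As $\Theta_0\subseteq C$, the lemma follows.
\end{proof}

\begin{lem}\label{growth}
Let $Y\subsetneq X$ be algebraic with $o\in Y$. Let $a_0\in G(E_\lambda)$ and $r,R\geq0$. Then: the distinct subvarieties $Y_a\subseteq S(r)$ with $a\in a_0N(R)$ have total degree $\gg e^{cR}$, uniformly in $Y$, $a_0$, and $r$.
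\end{lem}

\begin{proof}
An element of $G(E)$ fixing $o$ centralizes the Mumford--Tate algebra $\g_0$, so it is central. Thus $\Theta$ acts on $Y$ with kernel of bounded order. Let $\beta$ be the volume of $\Theta\backslash Y$. The map $(\Theta\cap aC(r)a^{-1})\backslash Y\to Y_a$ is generically injective, so
$$\deg Y_a\asymp\beta\cdot\#\bigl(\Theta aC(r)/C(r)\bigr).$$
Moreover $Y_a=Y_{a'}$ exactly when $a'\in\Theta aC(r)$. The total degree in question is therefore $\gg\beta\cdot\#(N(R)C/C)$. A unipotent one-parameter subgroup of $N$ shows that $\#(N(R)C/C)\gg e^{cR}$.

It remains to show that $\beta\gg1$. By Lemma \ref{stabilizer}, $\Theta$ lies in a maximal compact subgroup of $G(E_\lambda)$. There are finitely many of these up to conjugacy, so $\Theta$ has an orbit of size $O(1)$ on $G(E_\lambda)/C$. Apply the displayed formula to this orbit with $r=0$, and use that degrees are positive integers.
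\end{proof}

\subsection{Proof of Proposition \ref{zero estimate}.}

\begin{proof}[Proof of Proposition \ref{zero estimate}.]
For $\nu\in N(r)$ we have $\nu^{-1}C(r)\nu\subseteq C$. So $[x,a]\mapsto Q([x,a\nu])$ is defined on $S(r)$. It is the restriction of a Siegel modular form of the same weight as $Q$, and hence a section of $\OO(\delta)$ on the normalization of $\overline Z\subseteq\PP^m$ in $S(r)$. Let $W(r)\subsetneq S(r)$ be the common zero locus of these sections. By B\'ezout's inequality its irreducible components have total degree at most $\delta^n\deg S(r)\ll\delta^n\ell^{O(r)}$.

Let $J$ be a large integer constant and put $r_i:=J^i\lceil\log(2\delta)\rceil$. Suppose that $R\geq r_n$. For $0\leq i\leq n$, all the points $[o,\nu]$ with $\nu\in N(R-r_i)$ lie on $W(r_i)$. Let $d_i$ be the largest local dimension of $W(r_i)$ at these points. Then $n>d_0\geq\dots\geq d_n\geq0$, so $d_i=d_{i+1}$ for some $i$.

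Choose $a_0\in N(R-r_{i+1})$ and an algebraic $Y\ni o$ of dimension $d_{i+1}$ with $Y_{a_0}\subseteq W(r_{i+1})$. Let $a\in a_0N(r_{i+1}-r_i)$. Then $Y_a\subseteq W(r_i)$. Also $Y_a$ contains $[o,a]$, and $a\in N(R-r_i)$. So $Y_a$ is an irreducible component of $W(r_i)$. Lemma \ref{growth} now gives
$$e^{c(J-1)r_i}\ll\delta^n\ell^{O(r_i)}.$$
This is false for $J$ large, since $r_i\geq\log(2\delta)$. Hence $R<r_n$.
\end{proof}

In particular the $x_\nu$ are Zariski dense in $Z$. By \eqref{galois}, $Z$ is therefore defined over $K$.

\section{An auxiliary function.}

\begin{prop}\label{construction}
Let $k\in\Z^+$ be sufficiently large. Then: there is a form of degree $\ell^{O(k)}$ on $\PP^m$ which does not vanish identically on $Z$, and which vanishes at $x_\nu$ for all $\nu\in N(\lfloor\ell^{ck}\rfloor)$.
\end{prop}

Fix an embedding $\Qbar\subseteq\CC_v$, compatible with our identification of $T$ with the Tate module of the reduction. Fix a uniformizer $\varpi$ of $K_v$. Fix also a dense affine open $U\subseteq Z$ over $K$, contained in a standard affine chart of $\PP^m$, together with a presentation
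$$U=\{(t,z)\in\mathbb A^n\times\mathbb A^1:P(t,z)=0,\ \Delta(t)\neq0\}.$$
Here $P\in\OO_K[t,z]$ is monic in $z$, and $\Delta\in\OO_K[t]$ is a multiple of its discriminant. Write $\|t\|_w:=\max(1,|t_1|_w,\dots,|t_n|_w)$, and write $h$ for the absolute logarithmic Weil height.

\subsection{The covers.}

Let $\cG_k\to\cA$ be the finite \'etale scheme whose points over an abelian variety $B'$ are the subgroups of $\End(B'[\ell^k])$. Because of the level structure, its monodromy group is an $\ell$-group of order $\ell^{O(k)}$. We say that an endomorphism of $B'$ \emph{commutes with} such a point if it commutes with every element of the subgroup.

Let $u_\nu\in\cG_k(\Qbar)$ be the point over $x_\nu$ given by the image of $\n\cap\End(\nu T)$. As in \eqref{galois}, $\sigma(u_\nu)=u_{\sigma\nu\sigma^{-1}}$.

Each $B_\nu$ has good reduction and is defined over an unramified extension of $K_v$. Since $f$ commutes with $\nu$, it preserves $\nu T$. So $f$ is an endomorphism of the reduction of $B_\nu$. It commutes with $u_\nu$, and its Rosati norm $\tr(ff^\dagger)$ is independent of $\nu$. Finally, the behaviour of the Faltings height under isogeny and its comparison with the Weil height \cite{faltings} give
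\begin{equation}\label{height}
h(x_\nu)\ll1+R\qquad(\nu\in N(R)).
\end{equation}

\begin{lem}\label{few sheets}
The points $u_\nu$ with $x_\nu\in U$ lie on a single geometric component $U_k$ of $\cG_k|_U$, and $U_k$ is defined over $K$. For large $k$ and each such $\nu$, the endomorphism $f$ commutes with a proportion at most $\theta:=\ell^{-ck}$ of the fibre of $U_k$ over $x_\nu$.
\end{lem}

\begin{proof}
The preimage $X^\circ\subseteq X$ of $U$ is connected, and the Tate module is constant on it, equal to $T$. So $\n\cap\End(T)$ defines a map $X^\circ\to\cG_k|_U$. Let $U_k$ be the component containing its image.

By strong approximation there is a $\gamma\in\Gamma^\lambda$ such that $\gamma^{-1}\nu$ preserves $T$ and is trivial modulo $\ell^k$. Then $\gamma^{-1}$ identifies $B_\nu$ with the fibre at $\gamma^{-1}o$. It carries $\n=\nu\n\nu^{-1}$ and $f=\nu f\nu^{-1}$ to their conjugates under $\gamma^{-1}\nu$. These agree with $\n$ and $f$ modulo $\ell^k$. Thus $u_\nu\in U_k$. As these points form a nonempty Galois-stable set, $U_k$ is defined over $K$.

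Let $\Pi\subseteq1+\ell^2\End(T)$ be the closure of the geometric monodromy group of $U$. By the identification just made, the proportion we want is the Haar measure of the set of $\kappa\in\Pi$ such that $f$ commutes with $\kappa(\n\cap\End(T))\kappa^{-1}$ modulo $\ell^k$.

The group $\Pi$ contains the closure of the image of $\Gamma$ with finite index. Its Zariski closure is connected, because its elements are trivial modulo $\ell^2$. So $\Pi$ is an open subgroup of the $\Q_\ell$-points of the image of $\Res_{E/\Q}G$. By Section \ref{setup} there is a $y'\in\n\cap\End(T)$ such that some matrix entry of $[f,\kappa y'\kappa^{-1}]$ is a nonzero regular function on this connected group. By Weierstrass preparation in finitely many charts, this function is divisible by $\ell^k$ on a set of measure $O(\ell^{-ck})$.
\end{proof}

Write $d:=\deg(U_k/U)$, so that $d\leq\ell^{O(k)}$.

\subsection{The saving at $v$.}

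Let $\cF\to\cA$ be the scheme of endomorphisms $\varphi$ with $\tr(\varphi\varphi^\dagger)=\tr(ff^\dagger)$. It is finite and unramified over $\cA$, and it does not depend on $k$.

\begin{defn}
Let $u\in U_k(\CC_v)$ have image $x\in U(\CC_v)$. We call $u$ \emph{thin} if both of the following hold.
\begin{itemize}
\item $x$ is an integral point of $\cA$, congruent modulo $\varpi$ to a point defined over an unramified extension of $K_v$.
\item Some $\varphi\in\cF$ over the reduction of $x$ commutes with $u$, and commutes with at most $\theta d$ points of the fibre of $U_k$ over $x$.
\end{itemize}
\end{defn}

Thus every $u_\nu\in U_k$ is thin.

Choose $e_1,\dots,e_d\in K(U_k)$ which are linearly independent over $K(U)$ and integral over $\Z[t]$. Choose $b=b_k$ so that each satisfies an equation $e^r+a_1e^{r-1}+\dots+a_r=0$ with $a_j\in\Z[t]$ and $\deg a_j\leq jb$. Let
$$\mathcal E_D:=\Bigl\{\sum_iP_ie_i:P_i\in\Z[t],\ \deg P_i\leq D\Bigr\}.$$
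This is a free abelian group of rank at least $dD^n/n!$.

\begin{lem}\label{index}
Let $\tau\in\Z^+$, and let $D$ be sufficiently large in terms of $k$ and $\tau$. Let $\mathcal E_D'\subseteq\mathcal E_D$ consist of those $s$ such that
$$|s(u)|_v\leq|\varpi|_v^{\tau D}\,\|t(u)\|_v^{D+b}$$
for all thin $u$. Then: $\log[\mathcal E_D:\mathcal E_D']\ll\theta d(\tau D)^{n+1}$, with implied constant independent of $k$ and $\tau$.
\end{lem}

\begin{proof}
We first choose a model which is independent of $k$. Partition the special fibre of $\cA$ at $v$ into finitely many reduced locally closed strata $\Sigma$ over which $\cF$ is \'etale. Let $I_\Sigma$ be the ideal sheaf of $\overline\Sigma$ in $\PP^m_{\OO_v}$. It contains $\varpi$. Take the closure of $U$ in $(\PP^m\times\PP^n)_{\OO_v}$, using $t$ for the second factor. Blow up all the $I_\Sigma$ and apply de Jong's theorem. This gives a regular projective $\OO_v$-scheme $\cX$ in which the complement of the preimage of $U$ is a strict normal crossings divisor. Let $\cX^\circ$ be the preimage of $\cA$. Let $c_0\in\Z^+$ bound the multiplicities of $\varpi$ along the components of the special fibre of $\cX$.

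Let $p:\cX_k\to\cX$ be the normalization of $\cX$ in the pullback of $U_k$. Over $\cX^\circ$ it is a union of components of the pullback of $\cG_k$, and so it is \'etale of degree $d$ there. Call a geometric point of $\cX_k$ over $\cX^\circ$ \emph{marked} if some $\varphi\in\cF$ commutes with it and with at most $\theta d$ points of its fibre. The fibres of $\cF$ have bounded size, so each fibre of $p$ has $O(\theta d)$ marked points.

Let $\cD$ be a component of the special fibre of $\cX$ which meets $\cX^\circ$. The cover $p$ is tame, since its monodromy group is an $\ell$-group. By Abhyankar's lemma it is \'etale locally a disjoint union of quotients of Kummer covers. Hence the irreducible components of $p^*\cD$ are pairwise disjoint. Let $\cD'$ be the union of those whose geometric generic points are marked. It is a reduced Cartier divisor, it has degree $O(\theta d)$ over $\cD$, and
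$$\OO(-\cD')|_{\cD'}=p^*\OO(-\cD)|_{\cD'}.$$

Let $\mathcal L$ be the pullback to $\cX$ of $\OO(1)$ on $\PP^n$. By normality each $s\in\mathcal E_D$ is a section of $p^*\mathcal L^{D+b}$. We require $s$ to vanish on $c_0\tau D\cdot\cD'$ for every $\cD$. The logarithm of the index of the resulting subgroup is
$$\ll\sum_{\cD}\ \sum_{0\leq j<c_0\tau D}h^0\bigl(\cD',p^*(\mathcal L^{D+b}(-j\cD))\bigr).$$
Fix an ample $\mathcal M$ on $\cX$ such that $\mathcal M$, $\mathcal M\otimes\mathcal L^{-1}$, and all $\mathcal M(\cD)$ are globally generated. Multiplying by sections which do not vanish identically on $\cD$, we bound each term by $h^0(\cD',p^*\mathcal M^{D+b+c_0\tau D})$. Since $\dim\cD'=n$, asymptotic Riemann--Roch shows that this is $\ll\theta d(\tau D)^n$ for $D$ large. So the subgroup satisfies the claimed index bound.

It remains to check that it lies in $\mathcal E_D'$. Let $u$ be thin with image $x$, and lift $u$ to an integral point $\widetilde u$ of $\cX_k$. The reduction of $\widetilde u$ is marked. Let $\Sigma$ be the stratum containing the reduction of $x$. The pullback of $I_\Sigma$ to $\cX$ is the ideal of a vertical divisor $\sum m_{\cD}\cD$ with $m_{\cD}\leq c_0$.

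Suppose that $m_{\cD}>0$ and that $\widetilde u$ reduces into $p^{-1}(\cD)$. The preimage of $\Sigma$ in $\cD$ is a nonempty open subset, over which both $\cF$ and $\cX_k$ are finite \'etale. Being marked is locally constant over this subset. So $\widetilde u$ reduces into $\cD'$, near which $\cD'=p^*\cD$.

By normality it follows that, near the reduction of $\widetilde u$, the section $s$ lies in $I_\Sigma^{\tau D}\cdot p^*\mathcal L^{D+b}$. By the first condition in the definition of thinness, local sections of $I_\Sigma$ take values divisible by $\varpi$ at $x$. This gives the required inequality.
\end{proof}

\subsection{Discs.}

We next bound the cost of differentiating on $U_k$. What matters is that it is linear in $k$. Below, absolute values extend the usual ones on $\Q$, and $\sum_w$ is the sum over the places of a sufficiently large number field, weighted as in the absolute height.

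\begin{lem}\label{discs}
Let $\nu\in N$ with $x_\nu\in U$. Let $a$ be an $n$-tuple of roots of unity. Then: there are radii $r_w\in(0,1]$, almost all equal to $1$, with
$$\sum_w\log(1/r_w)\ll h(x_\nu)+k,$$
such that the following holds.
\begin{itemize}
\item The map $\zeta\mapsto t(x_\nu)+\zeta a$ on the disc $|\zeta|_w<r_w$ lifts to an analytic map to $U_k$ sending $0$ to $u_\nu$. If $w\mid v$, then all points of the lifted disc are thin.
\end{itemize}
\end{lem}

\begin{proof}
Write $t:=t(x_\nu)$. By Hensel's lemma, or the implicit function theorem at infinite places, the map lifts to $U$ through $x_\nu$ on a disc of radius
$$c_w\min(1,|\Delta(t)|_w)^{J}\,\|t\|_w^{-J}.$$
Here $J$ and the $c_w\in(0,1]$ are constants, with $c_w=1$ for almost all $w$. We may assume that $|\Delta|_w\geq\frac12|\Delta(t)|_w$ on the disc.

The affine coordinates of $U\subseteq\PP^m$ are fixed polynomials in $t$, $z$, and $\Delta^{-1}$. So, after increasing $J$ and decreasing $c_w$ for $w\mid v$, all points of the disc at such a $w$ are congruent to $x_\nu$ modulo $\varpi$. These radii contribute $O(1+h(x_\nu))$ to the sum.

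At an infinite place $U_k\to U$ splits over the disc, which is simply connected. At a finite place we use that $U_k\to U$ is dominated by a tower of $O(k)$ cyclic covers of degree $\ell$. Over a closed disc each such cover is obtained by taking the $\ell$-th root of a unit. A unit is a constant times $1+\eta$, where $\eta(0)=0$ and $|\eta|_w<1$. By the binomial series its root exists on the same disc if $w\nmid\ell$, and on a disc smaller by a factor $\ell^3$ if $w\mid\ell$. So $U_k\to U$ splits once we divide the radii at $w\mid\ell$ by $\ell^{O(k)}$.

Finally let $w\mid v$. The corresponding embedding into $\CC_v$ takes $u_\nu$ to a Galois conjugate, which is some $u_{\nu'}$ and hence thin. Each of the $d$ sections over the disc has constant reduction in $\cG_k$. So every point of the section through $u_{\nu'}$ is thin.
\end{proof}

\subsection{Proof of Proposition \ref{construction}.}

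\begin{proof}[Proof of Proposition \ref{construction}.]
Let $\tau:=\lfloor\varepsilon\theta^{-1/(n+1)}\rfloor$, with $\varepsilon>0$ a small constant. Let $D$ be large in terms of $k$. By Lemma \ref{index},
$$\log[\mathcal E_D:\mathcal E_D']<D\cdot\mathrm{rank}\,\mathcal E_D.$$
By the pigeonhole principle there is a nonzero $s=\sum P_ie_i\in\mathcal E_D'$ such that all coefficients of the $P_i$ have absolute value at most $e^D$.

Let $x_\nu\in U$, and suppose that $s$ has order $j\leq D$ at $u_\nu$. The $t_i$ are local coordinates there. Choose a tuple $a$ of roots of unity at which the leading form of $s$ is nonzero. Let $\xi\in\Qbar^\times$ be the coefficient of $\zeta^j$ in the restriction of $s$ to the disc of Lemma \ref{discs}. Cauchy's inequality gives
$$|\xi|_w\leq r_w^{-D}\,\|t(x_\nu)\|_w^{D+b}\cdot
\begin{cases}
|\varpi|_v^{\tau D}&w\mid v,\\
e^{O(D)}&w\mid\infty,\\
1&\text{otherwise.}
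\end{cases}$$
The first case uses that $s\in\mathcal E_D'$. The other two use the equations satisfied by the $e_i$, whose coefficients are negligible for $D$ large. By the product formula,
$$\tau\ll h(x_\nu)+k.$$
Now $\tau$ grows exponentially in $k$. So by \eqref{height} this inequality fails for all $\nu\in N(R)$, where $R:=\lfloor\ell^{ck}\rfloor$ with $c$ small and $k$ large. Hence $s$ vanishes to order greater than $D$ at $u_\nu$ whenever $\nu\in N(R)$ and $x_\nu\in U$.

The norm of $s$ from $K(U_k)$ to $K(t)$ is a nonzero polynomial of degree $\ll dD$. It vanishes to order at least $D$ at the finitely many corresponding points $t(x_\nu)$. By the theorem of Waldschmidt and Skoda, some nonzero polynomial in $t$ of degree $\ll d\leq\ell^{O(k)}$ vanishes at all of them. Write the $t_i$ as ratios of forms on $\PP^m$ with a common denominator, and clear it. Then multiply by that denominator and by a fixed form which vanishes on $Z\setminus U$ but not on $Z$. The result is the required form.
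\end{proof}

\section{Proof of Theorem \ref{simple}.\label{proof of simple}}

\begin{proof}[Proof of Theorem \ref{simple}.]
The image of $\h$ in a simple factor of $\g$ is semisimple and nonzero. If it is not simple, then we are in the situation of Section \ref{setup}. Applying Proposition \ref{zero estimate} to the form of Proposition \ref{construction} gives $\ell^{ck}\ll k$ for all large $k$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{isogeny}.}

\subsection{Galois distinguishes blocks.}

\begin{lem}\label{blocks}
Let $W,W'$ be blocks of $A$ which are isomorphic as $\h$-modules. Then: they are isomorphic as $\g$-modules.
\end{lem}

\begin{proof}
We first realize each block by an abelian variety, following the proof of \cite[Proposition 2.3.10]{deligne-shimura}. Let $\widetilde G$ be the simply connected cover of $M^{\mathrm{der}}$. For any sufficiently large CM field $E\subseteq\Qbar$, the module $W$ descends to a representation $W_E$ of $\widetilde G_E$. The Hodge cocharacter lifts from $M^{\mathrm{ad}}$ to a fractional cocharacter of $\widetilde G$. Each conjugate $W_E\otimes_{E,\iota}\CC$ is a tensor factor of a constituent of $V\otimes\CC$. So on it this cocharacter is either trivial or has two weights differing by $1$.

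Shift these weights into $\{0,1\}$ by a fractional cocharacter of $\Res_{E/\Q}\mathbb G_m$, using a partial CM type at the embeddings where the action is trivial. This makes $W_E$ a polarizable $\Q$-Hodge structure of type $\{(-1,0),(0,-1)\}$. Write it as $H_1(A_W,\Q)$, where $A_W$ is an abelian variety with an action of $E$ up to isogeny. The point of the adjoint Shimura variety given by $A_W$ is a projection of the one given by $A$. Hence $A_W$ is defined over $\Qbar$. Construct $A_{W'}$ in the same way, and enlarge $K$. The derived Mumford--Tate and $\ell$-adic algebras of $A\times A_W\times A_{W'}$ are again $\g$ and $\h$.

Now $W$ and $W'$ are Galois representations, irreducible under $\h$. After enlarging $K$, the hypothesis gives $W\cong W'\otimes\chi$, where $\chi:=\mathrm{Hom}_{\h}(W',W)$. The character $\chi$ is Hodge--Tate, so it comes from an algebraic Hecke character \cite[Chapter III]{serre}. Enlarge $E$ to contain the values of this character, extending scalars in $A_W$ and $A_{W'}$. Then $\chi$ is the realization of a rank one $E$-motive $\mathsf m$ in the category generated by CM abelian varieties \cite[Chapter I]{schappacher}.

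The motives $H_1(A_W)$ and $H_1(A_{W'})\otimes_E\mathsf m$ have the same Frobenius polynomials over $E$, as one sees under the embedding $E\subseteq\Qbar_\ell$. So their full $\ell$-adic realizations, which are semisimple, are isomorphic. In particular they have the same Hodge--Tate weights, and hence the same Hodge numbers.

Thus the Hodge structure of the second motive is $H_1(A'',\Q)$ for an abelian variety $A''$. It has the same adjoint Shimura point as $A_{W'}$, so it too is defined over $\Qbar$. By Theorem \ref{known}(1) this identification is Galois-equivariant after enlarging $K$. Faltings' theorem now gives a nonzero $E$-linear morphism of Hodge structures
$$H_1(A_W,\Q)\longrightarrow H_1(A_{W'},\Q)\otimes_E\mathsf m.$$
It is equivariant for the derived Mumford--Tate group, which acts trivially on $\mathsf m$. Hence $W\cong W'$ as $\g$-modules.
\end{proof}

\subsection{Proof of Theorem \ref{isogeny}.}

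\begin{proof}[Proof of Theorem \ref{isogeny}.]
Extend scalars to $\Qbar_\ell$. Since $L/K$ is Galois, $\af$ is an ideal of $\Lie H$. So $\af=\mathfrak z\oplus\af'$, where $\af'$ is an ideal of $\h$ and $\mathfrak z$ is central in $\Lie H$, hence in $\Lie M$. Then $\bfr=\mathfrak z\oplus\bfr'$, where $\bfr'$ is the sum of the simple factors of $\g$ in which $\af'$ has nonzero image.

An irreducible $\bfr$-constituent of $V\otimes\Qbar_\ell$ has the form $\chi\otimes W_1\otimes\dots\otimes W_r$. Here $\chi$ is a character of $\mathfrak z$, and the $W_i$ are blocks belonging to distinct factors of $\bfr'$. By Theorem \ref{simple} exactly one simple ideal of $\h$ acts nontrivially on $W_i$, so this ideal lies in $\af'$. The tensor product of the $W_i$ is $\h$-irreducible, being a tensor factor of an irreducible $\g$-constituent. A tensor product of two nontrivial modules of one simple Lie algebra is reducible, so these $r$ ideals are distinct.

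It follows that the constituent is irreducible under $\af$. Moreover its isomorphism class under $\af$ determines $\chi$ and the $\h$-modules $W_i$. By Lemma \ref{blocks} it therefore determines its isomorphism class under $\bfr$. By Schur's lemma the two commutants are equal.

Finally, if $A[\ell^2]\subseteq A(L)$, then each element of $\rho(\Gal(\Qbar/L))$ is the exponential of an element of $\af$. So this group has the same commutant as $\af$. That commutant is stable under $M$ because $\bfr$ is.
\end{proof}

\section{Proof of Corollary \ref{mt}.}

\begin{proof}[Proof of Corollary \ref{mt}.]
Let $\g_1$ be a simple factor of $\g$, and let $W$ be a block belonging to it. By Theorems \ref{simple} and \ref{known}(3), $\h$ acts on $W$ through a minuscule representation of a simple classical Lie algebra. As $W$ is not exceptional, the image of $\h$ is $\mathfrak{sl}(W)$, $\mathfrak{sp}(W)$, or $\mathfrak{so}(W)$, and it is not $\mathfrak{so}_8$.

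Suppose that this image is smaller than $\g_1$. No subalgebra lies strictly between it and $\mathfrak{sl}(W)$, so $\g_1=\mathfrak{sl}(W)$ and $\dim W>2$. The polarization shows that $W^*$ is also a block. It is isomorphic to $W$ under $\h$ but not under $\g$, contrary to Lemma \ref{blocks}.

So $\h$ surjects onto every simple factor of $\g$, and no factor has type $D_4$. Theorem \ref{known}(4) gives $\h=\g$, and then $H=M_{\Q_\ell}$.
\end{proof}

\section{Proof of Corollary \ref{numerical}.}

\begin{proof}[Proof of Corollary \ref{numerical}.]
An exceptional block has dimension at least $8$. A symplectic one has dimension $2^m$ with $m\geq5$, or $\binom{2k}{k}$ with $k\geq3$ odd. In particular a symplectic one has dimension at least $20$.

Consider a block occurring in a geometrically simple factor $A'$ of $A$. The irreducible constituents of $H_1(A')\otimes\Qbar$ are Galois conjugate, so the dimension of the block divides $2\dim A'$. If it equals $2\dim A'$, then the block is symplectic. So no block is exceptional when $\dim A'\leq7$.

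Now suppose that $\End_{\Qbar}(A)=\Z$. Then $V\otimes\Qbar$ is irreducible, and is a tensor product of one block for each simple factor of $\g$. The Hodge cocharacter has only two weights, so it is noncentral on exactly one of these blocks. It is nontrivial in each $\Q$-simple factor of $M^{\mathrm{ad}}$, so there is only one such factor. The blocks are therefore Galois conjugate. In particular they have a common dimension $w$, and they are all symplectic because their product is. Thus $2g$ is a power of $w$, and by hypothesis no block is exceptional.

In both cases Corollary \ref{mt} applies.
\end{proof}

\renewcommand{\refname}{References.}
\end{document}
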